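\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Xcal}{\mathcal X}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\avg}{avg}

\title{Stable log-log blow-up for the mass-critical Hartree equation in dimension four}
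\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the focusing mass-critical Hartree equation on $\R^4$ has an open set of radial $H^1$ data whose solutions blow up according to the log-log law, with the sharp constant, and concentrate exactly the mass of the ground state $Q$. This set contains $(1+a)Q$ for all small $a>0$, and it contains data of every supercritical mass. The spectral property behind the Merle--Rapha\"el theory is false for this equation, and the ground state has infinitely many internal modes. We replace that property by a monotonicity formula with an exponentially small error and by a Liouville theorem in exponentially weighted spaces.
\end{abstract}

\section{Introduction and main results}\label{Sec1}

This paper concerns the formation of singularities for the Hartree equation
\begin{equation}\label{eq1.1}
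i\partial_tu+\Delta u+(|x|^{-2}*|u|^2)u=0,\qquad u(0)=u_0\in H^1(\R^4),
\end{equation}
which is the gravitational Schr\"odinger--Poisson system in its mass-critical dimension. Let $Q$ be the positive radial solution of
\[
-\Delta Q+Q=(|x|^{-2}*Q^2)Q,\qquad m=\|Q\|_2^2 .
\]
It is unique and nondegenerate by the work of Krieger, Lenzmann and Rapha\"el \cite{KLR}, which Gu and Yang \cite{GY} extended to ground states in all dimensions. The dynamics up to mass $m$ is now understood. Solutions of smaller mass scatter \cite{MXZ09,MMRZ}, and the non-scattering solutions of mass $m$ have been classified \cite{MXZ10,GY,MMZ}. The next question is how solutions of larger mass blow up. For the local mass-critical Schr\"odinger equation, the stable mechanism is the log-log law of Perelman \cite{Per} and Merle and Rapha\"el \cite{MR03,MR04,MR05a,MR05b,MR06}. Yang, Roudenko and Zhao \cite{YRZ} found numerical and formal evidence for the same law in the Hartree case. To our knowledge, no solution of \eqref{eq1.1} with this rate has been constructed, and the blow-up rate has not been determined on any open set of data. We obtain both here, in the radial class.

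There is a structural obstruction to the known method. Write
\[
\Vcal[\rho]=|x|^{-2}*\rho,\quad V_u=\Vcal[|u|^2],\quad
M(u)=\int|u|^2,\quad \Dcal(u)=\int V_u|u|^2,\quad
E(u)=\frac12\|\nabla u\|_2^2-\frac14\Dcal(u).
\]
The ground state satisfies $\|\nabla Q\|_2^2=m$ and $\Dcal(Q)=2m$. Hardy's inequality gives $\Dcal(Q)\le m^2$, so $m\ge2$. The tail $m|x|^{-2}$ of $V_Q$ therefore exceeds the Hardy potential $|x|^{-2}$. The Merle--Rapha\"el theory requires a virial quadratic form to be coercive up to finitely many directions. Here one block of that form is $-\Delta+\frac12x\cdot\nabla V_Q$, which has infinite Morse index. For the same reason the linearized flow has infinitely many internal modes. They do not disperse, and the energy stored in them competes with the small parameter that drives the collapse.

We use the real pairing $\ip fg=\Rea\int f\bar g$ and the notation $\langle y\rangle=(1+|y|^2)^{1/2}$. For $b>0$, set
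\[
Q_b=\Bigl(1-\frac{ib}4|y|^2\Bigr)Q,\qquad
\|\eps\|_b^2=\int_{\R^4}\bigl(|\nabla\eps|^2+\langle by\rangle^{-2}|\eps|^2\bigr)\dd y .
\]

\begin{theorem}\label{Thm1.1}
For every $M_*>m$ there are $b_*,\delta_*>0$ with the following property. Let $u_0\in H^1_{\rm rad}(\R^4)$ satisfy $M(u_0)<M_*$ and
\begin{equation}\label{eq1.2}
u_0=\frac{e^{i\gamma_0}}{\lambda_0^2}(Q_{b_0}+\eps_0)\Bigl(\frac{\cdot}{\lambda_0}\Bigr),\qquad
0<b_0<b_*,\qquad
\|\eps_0\|_{b_0}+\lambda_0|E(u_0)|^{1/2}<\delta_*b_0
\end{equation}
for some $\lambda_0>0$ and $\gamma_0\in\R$. Then the solution of \eqref{eq1.1} blows up at a finite time $T$. There are $C^1$ functions $\lambda(t)>0$, $\gamma(t)$ and a function $u^*\in L^2$ such that, as $t\uparrow T$,
\begin{gather}
\lambda(t)=(1+o(1))\left(\frac{2\pi(T-t)}{\log|\log(T-t)|}\right)^{1/2},\label{eq1.3}\\
\lambda^2e^{-i\gamma}u(t,\lambda\,\cdot)\to Q\ \text{ in }\dot H^1,\qquad
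u(t)-\frac{e^{i\gamma}}{\lambda^2}Q\Bigl(\frac{\cdot}{\lambda}\Bigr)\to u^*\ \text{ in }L^2 .\label{eq1.4}
\end{gather}
\end{theorem}

In particular,
\[
\|\nabla u(t)\|_2\sim\|\nabla Q\|_2\left(\frac{\log|\log(T-t)|}{2\pi(T-t)}\right)^{1/2},
\qquad |u(t)|^2\rightharpoonup m\delta_{x=0}+|u^*|^2 .
\]
Let $\mathcal O$ be the set of radial data whose solution satisfies the hypotheses of Theorem~\ref{Thm1.1} at some time $t\ge0$, for some $M_*$. These hypotheses are open conditions, so $\mathcal O$ is open in $H^1_{\rm rad}(\R^4)$. Our second result locates this set. Put $\|f\|_\Sigma^2=\|f\|_{H^1}^2+\|xf\|_2^2$.

\begin{theorem}\label{Thm1.2}
\textup{(i)} There is $\delta_1>0$ such that $\mathcal O$ contains every radial $u_0$ with
\begin{equation}\label{eq1.5}
\|u_0-Q\|_\Sigma^2<\delta_1\bigl(M(u_0)-m\bigr).
\end{equation}
\textup{(ii)} For every $M>m$, the set $\mathcal O$ contains data of mass $M$.
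\end{theorem}

Thus, for any radial $h$ with $\|h\|_\Sigma<\infty$ and $\ip hQ>0$, the datum $Q+ah$ leads to stable log-log blow-up for all small $a>0$. If $\ip hQ<0$, the mass is subcritical and the solution scatters.

The proof rests on the fact that internal modes leave the collapsing core faster than the ground state does. In a self-similar frame with collapse parameter $b$, the equation contains the potential barrier $-b^2|y|^2/4$. The ground state tunnels through it at a rate of order $e^{-\pi/b}$, and a mode of frequency $\omega\in(0,1)$ does so at a rate of order $e^{-\pi(1-\omega)/b}$. We exploit this difference without analysing individual modes.

First, for each $\theta<1$, Proposition~\ref{Prop3.2} gives a functional that is nonincreasing up to an error $e^{-\pi\theta/b}$. Its proof does not involve the linearization at $Q$. The functional keeps the solution near $Q_b$ for an exponentially long rescaled time. Its dissipation forces the solution to decay almost like $e^{-\sqrt\theta|y|}$ on average over that time.

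Second, Proposition~\ref{Prop2.2} shows that, for $\theta$ near one, the linearized flow has no solution with this decay apart from the generalized null modes. Hence the remainder returns to size $o(b)$ before control is lost, and the argument can be restarted. The same functional, with a slightly smaller parameter, bounds the leakage from below and identifies the constant in \eqref{eq1.3}.

Newton's theorem is essential for the Liouville theorem, because it reduces the radial eigenvalue problem to four first-order equations with a sign structure. We do not treat nonradial data or other dimensions. Nor do we claim that negative energy and small mass excess suffice for \eqref{eq1.3}, as they do for the local equation.

We turn to earlier work and to the origin of the ideas used below. The log-log law for the local equation was predicted formally in \cite{LPSS}, among other works. Its stability is due to Rapha\"el \cite{Rap}, and the spectral property in low dimensions was checked with numerical assistance in \cite{FMR}. For arbitrary mass, Kwak and Kwon \cite{KK} recently excluded self-similar blow-up of the local equation. For \eqref{eq1.1}, blow-up solutions were constructed by Krieger, Lenzmann and Rapha\"el \cite{KLR}, by G\'omez, Schmid and Wu \cite{GSW}, and by Schmid and Wu \cite{SW}. Those constructions prescribe the asymptotic behavior at the singular time and are of pseudoconformal or collision type.

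Combining a virial identity with the outgoing mass flux is an idea of Merle and Rapha\"el \cite{MR06}, and mixed energy--virial functionals appear in \cite{RS}. The exponentially weighted virial identity is a one-dimensional Carleman identity, as in \cite{Dat}; see also \cite{KMM}. The passage from a Liouville theorem to relaxation follows the scheme of Martel and Merle \cite{MM}. The cumulative variable in Lemma~\ref{Lem2.1} is taken from \cite{GY}, and the sign argument there goes back to Leighton and Nehari \cite{LN}.

The Liouville theorem is proved in Section~\ref{Sec2} and the monotonicity formula in Section~\ref{Sec3}. Section~\ref{Sec4} combines them, and Section~\ref{Sec5} contains the proofs of the two theorems. We use the standard local theory in $H^1$ and $\Sigma$, including the conservation laws, continuous dependence, the virial identity and pseudoconformal invariance \cite{Caz}.

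\section{Rigidity of the linearized flow}\label{Sec2}

All functions below are radial, and $r=|y|$. Newton's theorem states that
\begin{equation}\label{eq2.1}
\Vcal[\rho](r)=\int\frac{\rho(y)\dd y}{\max\{r,|y|\}^2},\qquad
\partial_r\Vcal[\rho]=-\frac2{r^3}\int_{|y|<r}\rho .
\end{equation}
With Hardy's inequality $\|f/r\|_2\le\|\nabla f\|_2$, it gives
\begin{equation}\label{eq2.2}
V_f+r|\partial_rV_f|\le3\min\{\|\nabla f\|_2^2,\ M(f)r^{-2}\}.
\end{equation}
For $\zeta=\zeta_1+i\zeta_2$, let $\Lcal\zeta=L_+\zeta_1+iL_-\zeta_2$, where
\[
L_-=-\Delta+1-V_Q,\qquad L_+f=L_-f-2Q\Vcal[Qf].
\]
We need the following facts from \cite[Theorems~3--4]{KLR} and \cite[Theorem~1.1, Lemmas~2.3, 4.1 and 4.4]{GY}. The forms of $L_\pm$ are compact perturbations of the $H^1$ inner product. The operator $L_-$ is nonnegative with kernel $\R Q$. The operator $L_+$ has trivial radial kernel and is nonnegative on $Q^\perp$. The function $z=r^{3/2}Q$ satisfies $z'/z\to-1$, and $e^rz$ has a positive limit at infinity. By the equation, $Q$ is smooth and its derivatives are $O(e^{-r})$.

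With $\Lambda=2+y\cdot\nabla$ and $\sigma=\|yQ\|_2^2$, direct computation gives
\begin{equation}\label{eq2.3}
L_+\Lambda Q=-2Q,\quad L_-(|y|^2Q)=-4\Lambda Q,\quad
\ip Q{\Lambda Q}=0,\quad \ip{|y|^2Q}{\Lambda Q}=-\sigma .
\end{equation}
A null vector $f$ of the form of $L_+$ on $Q^\perp$ satisfies $L_+f\in\R Q$. It is therefore a multiple of $\Lambda Q$, which is not orthogonal to $|y|^2Q$. The usual compactness argument, as in \cite[Lemma~5.2]{GY}, yields
\begin{equation}\label{eq2.4}
\ip{\Lcal\zeta}\zeta\ge c\|\zeta\|_{H^1}^2-C\bigl(\ip\zeta Q^2+\ip\zeta{|y|^2Q}^2+\ip\zeta{iQ}^2\bigr).
\end{equation}
Let $\Xcal$ be the subspace of $H^1_{\rm rad}$ orthogonal, for $\ip\cdot\cdot$, to $Q$, $|y|^2Q$, $iQ$ and $i\Lambda Q$. Fix $c_0\in(0,1)$ such that $\ip{\Lcal\zeta}\zeta\ge c_0\|\zeta\|_2^2$ on $\Xcal$, and fix
\[
\sqrt{1-c_0}<\kappa_0<1 .
\]

\begin{lemma}\label{Lem2.1}
Let $f,g$ be real, with $f+ig\in\Xcal$ and $e^{\kappa_0r}(f+ig)\in L^2$. If
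\[
L_-g=\omega f,\qquad L_+f=\omega g+c'Q
\]
for some $\omega,c'\in\R$, then $f=g=0$.
\end{lemma}

\begin{proof}
If $f=0$, then $g\in\ker L_-$, and so $g=0$. Suppose $f\ne0$. For $\zeta=f+ig$ we have $\ip{\Lcal\zeta}\zeta=2\omega\ip fg\le|\omega|\|\zeta\|_2^2$, hence $|\omega|\ge c_0$. After replacing $g$ by $\pm(g+c'Q/\omega)$, we may assume that $c'=0$ and $\omega\ge c_0$. By elliptic regularity, $f$ and $g$ are smooth. Put
\[
\rho=z^2,\qquad \phi=f/Q,\qquad \psi=g/Q,\qquad \Psi=\Vcal[Qf],\qquad F(r)=\int_0^r\rho\phi .
\]
Then $F(0)=0$, and $F(\infty)=0$ because $f\perp Q$. The two equations and \eqref{eq2.1} give
\[
\rho\psi'=-\omega F,\qquad -(\rho\phi')'=\rho(\omega\psi+2\Psi),\qquad \Psi'=-4\pi^2r^{-3}F .
\]
Thus $X=(-F,\ \phi,\ -\rho\phi',\ -\omega\psi-2\Psi)$ solves
\begin{equation}\label{eq2.5}
X_1'=-\rho X_2,\quad X_2'=-\rho^{-1}X_3,\quad X_3'=-\rho X_4,\quad
X_4'=-(\omega^2+8\pi^2Q^2)\rho^{-1}X_1 .
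\end{equation}
If all four components are positive at some radius, then they increase as $r$ decreases, which contradicts $X_1(0)=0$. The same applies to $-X$. It therefore suffices to show that the components have the same strict sign for large $r$.

Set $Y=(X_1/z,\ zX_2,\ X_3/z,\ zX_4)$. Since $z'/z\to-1$, we have $Y'=(B+o(1))Y$ at infinity, where
\[
BY=(Y_1-Y_2,\ -Y_2-Y_3,\ Y_3-Y_4,\ -Y_4-\omega^2Y_1).
\]
The eigenvalues of $B$ solve $(\mu^2-1)^2=\omega^2$. The eigenvalue $\mu_0=-\sqrt{1+\omega}$ has the positive eigenvector $e=(1,\ 1-\mu_0,\ \omega,\ \omega(1-\mu_0))$. The other three have real part at least $-\sqrt{1-c_0}$.

We check the decay of $Y$. Since $\Psi$ is bounded, both $e^{\kappa_0r}Y_2$ and $e^{\kappa_0r}Y_4$ belong to $L^2(1,\infty)$. The functions $X_3=z'Y_2-zY_2'$ and $X_3'=-zY_4$ are integrable at infinity, so $X_3\to0$. Hence
\[
Y_1=z^{-1}\int_r^\infty zY_2,\qquad Y_3=z^{-1}\int_r^\infty zY_4
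\]
are $O(e^{-\kappa_0r})$. It follows that $\liminf_{r\to\infty}e^{\kappa_0r}|Y|<\infty$.

Write $Y=y_0e+Y_*$, with $Y_*$ in the complementary invariant subspace. Choose $\kappa'\in(\sqrt{1-c_0},\kappa_0)$ and a Euclidean norm on this subspace for which $BY_*\cdot Y_*\ge-\kappa'|Y_*|^2$. Then
\[
|Y_*|'\ge-\kappa'|Y_*|-o(|Y|),\qquad |y_0|'\le-|y_0|+o(|Y|).
\]
For fixed $\nu>0$, the cone $|Y_*|\ge\nu|y_0|$ is thus forward invariant at large radii. A nonzero solution in this cone satisfies $|Y|\ge e^{-(\kappa'+o(1))r}$, which we have excluded. So $Y_*=o(y_0)$, and the four components eventually have the sign of $y_0$.
\end{proof}

Consider the projected linearized equation
\begin{equation}\label{eq2.6}
\partial_s\zeta=-i\Lcal\zeta+im^{-1}\ip\zeta{L_+Q}Q .
\end{equation}
It is a bounded perturbation of the free Schr\"odinger equation on $H^1$. By \eqref{eq2.3}, its flow $e^{s\mathcal A}$ preserves $\Xcal$ and the form $\ip{\Lcal\zeta}\zeta$. By \eqref{eq2.4}, it is an orthogonal group on $\Xcal$ for the inner product $\ip{\Lcal\,\cdot}\cdot$.

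\begin{proposition}\label{Prop2.2}
If $\zeta(s)=e^{s\mathcal A}\zeta_0$ with $\zeta_0\in\Xcal$, and
\begin{equation}\label{eq2.7}
\sup_{L\ge1}\frac1{2L}\int_{-L}^L\|e^{\kappa_0r}\zeta(s)\|_2^2\dd s<\infty,
\end{equation}
then $\zeta_0=0$.
\end{proposition}

\begin{proof}
Regard $\zeta$ as a pair $(\zeta_1,\zeta_2)$ and complexify $\Xcal$. By the mean ergodic theorem, $(2L)^{-1}\int_{-L}^Le^{-i\omega s}\zeta(s)\dd s$ converges to the projection of $\zeta_0$ onto $\ker(\mathcal A-i\omega)$. By \eqref{eq2.7} and Fatou's lemma, this projection has a finite weighted norm. Write it as the pair $(f,ig)$. The real parts of $f,g$ and their imaginary parts satisfy the hypotheses of Lemma~\ref{Lem2.1}, so the projection vanishes.

Hence $\zeta_0$ lies in the continuous spectral subspace. Restriction from $\Xcal$ to $L^2(|y|<R)$ is compact. The RAGE theorem \cite[Theorem~XI.115]{ReS} therefore shows that the time average of $\|\zeta(s)\|_{L^2(|y|<R)}^2$ tends to zero for every $R$. By \eqref{eq2.7}, so does the time average of $\|\zeta(s)\|_2^2$.

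If $\xi\in\Xcal$ is in the domain of $\mathcal A$, then $\Lcal e^{s\mathcal A}\xi$ is bounded in $L^2$ by \eqref{eq2.6}. Averaging the identity $\ip{\Lcal\xi}{\zeta_0}=\ip{\Lcal e^{s\mathcal A}\xi}{\zeta(s)}$ gives $\ip{\Lcal\xi}{\zeta_0}=0$. Such $\xi$ are dense, so $\zeta_0=0$.
\end{proof}

\section{The monotonicity formula}\label{Sec3}

The results of this section hold for every radial solution of mass less than $M_*$. Fix $\theta\in(0,1)$. Constants may depend on $M_*$ and $\theta$, and $\beta>0$ is a small parameter.

The reduced form of a radial function $f$ is $Z=\sqrt2\,\pi r^{3/2}f$, so that $\int_0^\infty|Z|^2\dd r=M(f)$. If $i\partial_sf+\Delta f+Wf=F$ with $W$ real, then
\[
iZ_s+Z_{rr}+UZ=\mathsf F,\qquad U=W-\frac3{4r^2},
\]
where $\mathsf F$ is the reduced form of $F$. Put $j=\Ima(\bar ZZ_r)$.

\begin{lemma}\label{Lem3.1}
Let $A\in C_c^3[0,\infty)$ equal $0$ or $r$ near the origin, and let $k$ be a real $C^1$ function such that $A'k$ vanishes near the origin. Then
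\begin{equation}\label{eq3.1}
\frac{\mathrm d}{\mathrm ds}\int Aj
=\int\bigl(2A'|Z_r+kZ|^2+\Wcal|Z|^2\bigr)+\Rea\int\mathsf F\,(2A\bar Z_r+A'\bar Z),
\end{equation}
where $\Wcal=2(A'k)'-2A'k^2-\frac12A'''+AU_r$. On any interval where $A'=2kA$,
\begin{equation}\label{eq3.2}
\Wcal=A\bigl((k^2-k')'+U_r\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{eq3.1} equals $\Rea\int iZ_s(2A\bar Z_r+A'\bar Z)$. Substituting the equation and integrating by parts gives the case $k=0$. The general case follows from
\[
\int A'|Z_r|^2=\int A'|Z_r+kZ|^2+\int\bigl((A'k)'-A'k^2\bigr)|Z|^2 .
\]
If $A'=2kA$, then $2(A'k)'-2A'k^2=(8kk'+4k^3)A$ and $A'''=(2k''+12kk'+8k^3)A$. This proves \eqref{eq3.2}. As with the usual localized virial identity, the formula extends to $H^1$ solutions by regularization.
\end{proof}

For $T_0\in\R$ and $t<T_0$, introduce the self-similar frame
\begin{equation}\label{eq3.3}
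\ell(t)=\sqrt{2\beta(T_0-t)},\qquad \dd\tau=\ell^{-2}\dd t,\qquad w(\tau,y)=\ell^2u(t,\ell y).
\end{equation}
The function $P=e^{i\beta|y|^2/4}w$ solves
\[
iP_\tau+\Delta P+\frac{\beta^2|y|^2}4P+V_PP=0 .
\]
For the rest of this section, $Z$ is the reduced form of $P$ and $\xi=\beta r$. Thus $\mathsf F=0$, and \eqref{eq2.2} gives
\begin{equation}\label{eq3.4}
U_r=\frac{\beta\xi}2+O(r^{-3}).
\end{equation}
Fix $\xi_0\in(2\sqrt\theta,2)$. We construct one weight beyond $\xi_0$ and one inside the barrier.

\emph{The outer weight.} We choose $a\in C^3[0,\infty)$ so that $a$ and $G=1-(\xi^2-a^2)/4$ satisfy
\[
a=0\ \text{ on }[0,\xi_0],\qquad a>0\ \text{ and }\ 0<aa'<\xi\ \text{ on }(\xi_0,\infty),\qquad G=c_1\xi^{-2}\ \text{ on }[3,\infty)
\]
for some $c_1>0$. To do so, take $a=(\xi-\xi_0)^4$ on a short interval to the right of $\xi_0$, on which $G$ remains positive. Take $c_1$ small, interpolate $G$ smoothly up to $\xi=3$ with $-\xi/2<G'<0$, and define $a$ from $G$. Then $G$ is positive and decreasing. Put
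\[
\alpha=\xi-a,\qquad \Phi=1-\frac{a\alpha}2=G+\frac{\alpha^2}4 .
\]
We have $\alpha=\xi$ and $\Phi=1$ on $[0,\xi_0]$, and
\begin{equation}\label{eq3.5}
c\langle\xi\rangle^{-2}\le\Phi\le C\langle\xi\rangle^{-2},\qquad \frac{\alpha^2}4\le(1-c)\Phi .
\end{equation}

\emph{The barrier weight.} Choose a smooth function $\vartheta$ on $[0,\xi_0]$ with $\vartheta(0)=\theta$, $\vartheta'>0$ and $\vartheta>\xi^2/4$ on $[0,\xi_0)$, such that $\vartheta=\xi^2/4+(\xi_0-\xi)^8$ near $\xi_0$. Let $\kappa=(\vartheta-\xi^2/4)^{1/2}$ on $[0,\xi_0]$ and $\kappa=0$ beyond. Then $\kappa\in C^3$, and
\[
(\kappa^2+\xi^2/4)'\ge c\ \text{ on }[0,4],\qquad \frac{\pi\theta}2<\int_0^\infty\kappa<\frac\pi2 .
\]
The second pair of inequalities holds because $\theta<\vartheta<1$ on $(0,\xi_0]$. For $1\le r\le4/\beta$, define
\[
k(r)=\kappa(\beta r)\Bigl(1-\frac1r\Bigr)+\beta,\qquad \varphi(r)=\int_1^rk,\qquad \Theta=\varphi(4/\beta),
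\]
and put $\varphi=\Theta$ for $r\ge4/\beta$. For small $\beta$,
\begin{equation}\label{eq3.6}
\frac{\pi\theta}\beta\le2\Theta\le\frac\pi\beta,\qquad
\varphi\ge\Theta-4\ \text{ if }\xi\ge\xi_0,\qquad
\varphi\le\Theta-\frac c\beta\ \text{ if }\xi\le\sqrt\theta .
\end{equation}
Let $A=\chi e^{2\varphi}$. Here $\chi$ vanishes outside $[1,4/\beta]$, is a fixed nondecreasing function on $[1,2]$, equals one on $[2,3/\beta]$, and is a fixed smooth function of $\xi$ on $[3/\beta,4/\beta]$. Define
\begin{equation}\label{eq3.7}
\begin{gathered}
\Fcal=\ell^2E(u)+\frac12\int_{\R^4}\Bigl(\alpha(\beta r)\Ima(\bar ww_r)+\Phi(\beta r)|w|^2\Bigr)\dd y-\frac m2,\\
\Ical=\int_0^\infty Aj\dd r,\qquad \Gcal=\Fcal-\beta e^{-2\Theta}\Ical .
\end{gathered}
\end{equation}

\begin{proposition}\label{Prop3.2}
There are $R,c,C>0$ such that, for all small $\beta$ and all $T_0$,
\begin{equation}\label{eq3.8}
\frac{\mathrm d\Gcal}{\mathrm d\tau}\le\beta e^{-2\Theta}(C-c\,\Ecal),
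\end{equation}
where
\[
\Ecal=\int_{|y|\ge R}e^{2\varphi}\Bigl(\beta|\nabla w|^2+\beta\langle\beta y\rangle^{-2}|w|^2+|y|^{-2}|w|^2\Bigr)\dd y .
\]
\end{proposition}

\begin{proof}
The integrated form of \eqref{eq3.8} passes to $H^1$ limits on compact time intervals. We may therefore assume that $u$ has finite variance. In terms of $P$,
\[
2\Fcal=\Bigl(2\ell^2E(u)+\beta\Ima\int\bar u\,x\cdot\nabla u\Bigr)+M(u)-m-\int aj\dd r+\frac12\int a^2|Z|^2\dd r ,
\]
with $a=a(\beta r)$. The bracket is constant by the virial identity. We differentiate the last term with the continuity equation. For the term before it we use Lemma~\ref{Lem3.1} with $k=0$, which extends to weights of linear growth when the variance is finite. Since $G'=(aa'-\xi)/2$, completing the square and using \eqref{eq3.4} gives
\[
2\frac{\mathrm d\Fcal}{\mathrm d\tau}
=-2\beta\int a'\Bigl|Z_r-\frac{ia}2Z\Bigr|^2
+\int\Bigl(\beta aG'+\frac{\beta^3}2a'''+O(\beta^3a\xi^{-3})\Bigr)|Z|^2 .
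\]
For $\xi\ge3$ we have $a'\ge c$, $aG'\le-c\xi^{-2}$ and $|a'''|+a\xi^{-3}\le C\xi^{-2}$. Moreover, $Z_r-iaZ/2$ is the reduced form of
\[
e^{i\beta r^2/4}\Bigl(w_r+\Bigl(\frac{i\alpha}2+\frac3{2r}\Bigr)w\Bigr),
\]
and $\alpha+1/r\le C/\xi$. Consequently,
\begin{equation}\label{eq3.9}
\frac{\mathrm d\Fcal}{\mathrm d\tau}\le-c\beta\,\Ecal_{\rm out}+C\beta^3\int_{\xi_0\le\xi\le3}|Z|^2,
\qquad
\Ecal_{\rm out}=\int_{\beta|y|\ge3}\bigl(|\nabla w|^2+\langle\beta y\rangle^{-2}|w|^2\bigr).
\end{equation}

Next apply Lemma~\ref{Lem3.1} to $\Ical$. For $2\le r\le3/\beta$, formulas \eqref{eq3.2} and \eqref{eq3.4} give
\[
e^{-2\varphi}\Wcal=\beta(\kappa^2)'\Bigl(1-\frac1r\Bigr)^2+\frac{\beta\xi}2+\frac{2\kappa^2}{r^2}\Bigl(1-\frac1r\Bigr)
+O(\beta^2+\beta r^{-2}+r^{-3}).
\]
The first two terms add up to at least $c\beta$. Either $\kappa^2\ge\theta/2$, or $r^{-2}\le C\beta^2$. Hence there is a fixed $R\ge2$ such that
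\[
\Wcal\ge ce^{2\varphi}(\beta+r^{-2}),\qquad A'\ge2\beta e^{2\varphi}\qquad(R\le r\le3/\beta).
\]
On $[1,R]$ we have $A'\ge0$ and $|\Wcal|\le C$. On $[3/\beta,4/\beta]$ we have $|A'|+|\Wcal|\le C\beta e^{2\Theta}$. Since $k$ and $\xi$ are bounded on these intervals, we obtain
\begin{equation}\label{eq3.10}
\frac{\mathrm d\Ical}{\mathrm d\tau}\ge c\,\Ecal_{\rm in}-C-C\beta e^{2\Theta}\Ecal_{\rm out},\qquad
\Ecal_{\rm in}=\int_{R\le|y|\le3/\beta}e^{2\varphi}\bigl(\beta|\nabla w|^2+(\beta+r^{-2})|w|^2\bigr).
\end{equation}
By \eqref{eq3.6}, the error in \eqref{eq3.9} is at most $C\beta^2e^{-2\Theta}\Ecal_{\rm in}$. Subtract $\beta e^{-2\Theta}$ times \eqref{eq3.10} from \eqref{eq3.9}. For small $\beta$, the errors involving $\Ecal_{\rm in}$ and $\Ecal_{\rm out}$ are both absorbed. Since $\Ecal\le C(\Ecal_{\rm in}+e^{2\Theta}\Ecal_{\rm out})$, this proves \eqref{eq3.8}.
\end{proof}

\section{Modulation and relaxation to the ground state}\label{Sec4}

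We continue to assume $M(u)<M_*$. When a phase rotation and rescaling of $u(t)$ is close to $Q$ in $\dot H^1$, we write
\begin{equation}\label{eq4.1}
u(t,x)=\frac{e^{i\gamma}}{\lambda^2}v\Bigl(s,\frac x\lambda\Bigr),\qquad
v=Q+h=Q_b+\eps,\qquad \dd s=\lambda^{-2}\dd t,
\end{equation}
with
\begin{equation}\label{eq4.2}
\ip\eps{|y|^2Q}=\ip\eps{i\Lambda Q}=\ip\eps{iQ}=0 .
\end{equation}
At $Q$, the derivatives of $\eps$ with respect to $(\log\lambda,\gamma,b)$ are $\Lambda Q$, $-iQ$ and $i|y|^2Q/4$. Their pairings with the three functions in \eqref{eq4.2} form an invertible matrix by \eqref{eq2.3}. The implicit function theorem therefore gives locally unique parameters, and they are $C^1$ in time. For $b>0$, put
\[
\delta=\frac{\|\eps\|_b+\lambda|E(u)|^{1/2}}b,\qquad \|\eps\|_*=\|e^{-r/2}\eps\|_2\le C\|\nabla\eps\|_2 .
\]
Under \eqref{eq1.2}, imposing \eqref{eq4.2} changes the parameters $(\log\lambda_0,\gamma_0,b_0)$ by $O(\delta_*b_0)$, and then $\delta(0)\le C\delta_*$.

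Assume that $b>0$ is small and $\delta\le1$. Then $\|h\|_b\le Cb$ and $M(h)\le C$. Substituting \eqref{eq4.1} into \eqref{eq1.1} and using \eqref{eq2.3}, we find
\begin{gather}
i\eps_s+\Delta\eps+(V_v-\gamma_s)\eps=i\frac{\lambda_s}\lambda\Lambda\eps+N,\label{eq4.3}\\
N=i\Bigl(\frac{\lambda_s}\lambda+b\Bigr)\Lambda Q-\frac{b_s}4|y|^2Q
+\bigl(\gamma_s-1-2\Vcal[Q\eps_1]-V_h\bigr)Q_b+\frac b4\frac{\lambda_s}\lambda\Lambda(|y|^2Q).\notag
\end{gather}

\begin{lemma}\label{Lem4.1}
For each $\kappa_1<1$,
\begin{equation}\label{eq4.4}
\Bigl|\frac{\lambda_s}\lambda+b\Bigr|+|\gamma_s-1|+|b_s|+\|e^{\kappa_1r}N\|_2\le C(\|\eps\|_*+b^2),\qquad |\ip\eps Q|\le Cb^2,
\end{equation}
and
\begin{equation}\label{eq4.5}
i\eps_s-\Lcal\eps=i\Bigl(\frac{\lambda_s}\lambda+b\Bigr)\Lambda Q+(\gamma_s-1)Q-\frac{b_s}4|y|^2Q+\mathcal R,\qquad
\|\langle y\rangle^{-1}\mathcal R\|_2\le Cb^2 .
\end{equation}
\end{lemma}

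\begin{proof}
Let $\mathrm{Mod}$ be the sum of the first three terms in \eqref{eq4.4}. By \eqref{eq2.1} and \eqref{eq2.2},
\[
V_h\le Cb^2,\qquad |\Vcal[Q\eps_1]|\le C\min\{b,\ r^{-1}\|\eps\|_*\}.
\]
Thus \eqref{eq4.3} has the form \eqref{eq4.5} with $\|\langle y\rangle^{-1}\mathcal R\|_2\le Cb(b+\mathrm{Mod})$. Pair this equation with $i|y|^2Q$, $\Lambda Q$ and $Q$. The time derivative drops out by \eqref{eq4.2}. The parameter terms contribute
\[
-\sigma\Bigl(\frac{\lambda_s}\lambda+b\Bigr),\qquad \frac\sigma4b_s,\qquad m(\gamma_s-1)-\frac\sigma4b_s .
\]
Hence $\mathrm{Mod}\le C(\|\eps\|_*+b^2)$, and the bounds on $N$ and $\mathcal R$ follow. Finally, $E(Q)=0$ and $E'(Q)=-Q$, so \eqref{eq2.2} gives $\lambda^2E(u)=E(v)=-\ip\eps Q+O(b^2)$.
\end{proof}

Fix $\theta\in(0,1)$. In what follows, $\eta$ is small depending on $M_*$ and $\theta$, and $\beta$ is small depending on $\eta$. We call an interval $[t_1,t_2]$ \emph{controlled} if
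\[
(1-\eta)\beta\le b\le2\beta,\qquad \delta\le\eta
\]
throughout it. On such an interval, \eqref{eq4.4} gives
\begin{equation}\label{eq4.6}
-\frac12\frac{\mathrm d}{\mathrm dt}\lambda^2=-\frac{\lambda_s}\lambda=b\,\bigl(1+O(\delta+b)\bigr).
\end{equation}
We use the frame \eqref{eq3.3} with $T_0$ defined by $\lambda(t_2)^2=2b(t_2)(T_0-t_2)$, and we put $q=\ell/\lambda$. Suppose that $b$ and $-\lambda_s/\lambda$ take values in $[b_-,b_+]$. Integrating \eqref{eq4.6} backward from $t_2$ gives
\begin{equation}\label{eq4.7}
\frac\beta{b_+}\le q^2\le\frac\beta{b_-}\qquad\text{on }[t_1,t_2].
\end{equation}
In particular, $1/3\le q^2\le1+C\eta$ on the whole interval, whatever its length. Also $w=q^2e^{i\gamma}v(q\,\cdot)$ and $\dd s=q^2\dd\tau$.

\begin{lemma}\label{Lem4.2}
On a controlled interval,
\begin{equation}\label{eq4.8}
c\|\eps\|_\beta^2-C\bigl(\beta^3+\lambda^2|E|\bigr)\le
\Gcal-\frac\sigma8\bigl((b-\beta)^2-\beta^2\bigr)
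\le C\bigl(\|\eps\|_\beta^2+\beta^3+\lambda^2|E|\bigr),
\end{equation}
where $E=E(u)$ and the constants do not depend on $\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq3.6}, the region $\beta r\le\sqrt\theta$ contributes $O(e^{-c/\beta})$ to $e^{-2\Theta}\Ical$. In the remaining region $Q_b$ is exponentially small, so the contribution is $O(\|\eps\|_\beta^2+e^{-c/\beta})$. Hence $\Gcal-\Fcal=O(\beta^3)$.

Put $\tilde\alpha=q\alpha(\beta r/q)$ and $\tilde\Phi=\Phi(\beta r/q)$. These equal $\beta r$ and $1$ for $r\le c/\beta$. A change of variables gives
\[
\Fcal=E(v)+\frac12\int\bigl(\tilde\alpha\Ima(\bar vv_r)+\tilde\Phi|v|^2\bigr)-\frac m2+O(\lambda^2|E|).
\]
We expand in $h=v-Q$. By \eqref{eq2.2}, $V_h\le C\beta^2\langle\beta y\rangle^{-2}$. The cubic term of $E(v)$ is therefore $O(\beta^3)$, and the quartic term is $O(\beta^4)$. Up to exponentially small errors, the linear terms of the energy and the mass cancel, and the linear term of the current is
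\[
-\beta\ip{\Lambda Q}{h_2}=-\frac\sigma4b\beta .
\]
The quadratic part is $\Qcal(h)/2$, where
\[
\Qcal(h)=\int\Bigl(|\nabla h|^2+\tilde\alpha\Ima(\bar hh_r)+(\tilde\Phi-V_Q)|h|^2-2Qh_1\Vcal[Qh_1]\Bigr).
\]
Insert $h=\eps-ib|y|^2Q/4$. By \eqref{eq2.3} and \eqref{eq4.2}, $\Qcal(h)=\sigma b^2/4+\Qcal(\eps)+O(\beta^3)$. Clearly $\Qcal(\eps)\le C\|\eps\|_\beta^2$.

For the lower bound, take a partition $\chi_1^2+\chi_2^2=1$ at the scale $\beta^{-1/2}$, with $\chi_1=1$ for $r\le\beta^{-1/2}$ and $\chi_1=0$ for $r\ge2\beta^{-1/2}$. Then
\[
\Qcal(\eps)=\Qcal(\chi_1\eps)+\Qcal(\chi_2\eps)+O(\beta)\|\eps\|_\beta^2 .
\]
On the support of $\chi_1$ we have $\tilde\Phi=1$ and $\tilde\alpha=O(\beta^{1/2})$. So \eqref{eq2.4}, \eqref{eq4.2} and \eqref{eq4.4} give $\Qcal(\chi_1\eps)\ge c\|\chi_1\eps\|_\beta^2-C\beta^4$. On the support of $\chi_2$ we have $V_Q\le C\beta\tilde\Phi$, and $Q$ is $O(e^{-\beta^{-1/2}})$. Since $q^2\le1+C\eta$, \eqref{eq3.5} gives $\tilde\alpha^2/4\le(1-c)\tilde\Phi$. Thus $\Qcal(\chi_2\eps)\ge c\|\chi_2\eps\|_\beta^2$, and \eqref{eq4.8} follows.
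\end{proof}

\begin{proposition}\label{Prop4.3}
For each $\theta\in(0,1)$ there are $K,\delta_\theta,\beta_\theta>0$ with the following property. Suppose that $\delta(t_1)\le\delta_\theta$ and $\beta:=b(t_1)\le\beta_\theta$, and put $S=\beta^2e^{2\Theta}$. Then the solution and its decomposition exist for $0\le s-s(t_1)\le S$, and on this interval
\begin{equation}\label{eq4.9}
\Bigl|\frac b\beta-1\Bigr|+\delta\le K\bigl(\delta(t_1)+\beta^{1/2}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $[t_1,t_2]$ be a controlled interval of $s$-length at most $S$. By \eqref{eq3.8},
\[
\Gcal(t_2)\le\Gcal(t_1)+C\beta e^{-2\Theta}S=\Gcal(t_1)+C\beta^3 .
\]
Since $\lambda$ decreases, Lemma~\ref{Lem4.2} gives \eqref{eq4.9} at $t_2$, with $K$ independent of $\eta$. If $\delta_\theta$ and $\beta_\theta$ are small, this strictly improves the bounds that define a controlled interval. By \eqref{eq4.6}, $\lambda$ is bounded below on bounded $s$-intervals, and so $\|\nabla u\|_2$ is bounded there. A continuity argument completes the proof.
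\end{proof}

Estimate \eqref{eq4.9} loses the factor $K$ and cannot be iterated by itself. The next result recovers this loss.

\begin{proposition}\label{Prop4.4}
Let $\kappa_0^2<\theta<1$. After decreasing $\delta_\theta$ and $\beta_\theta$, the following holds under the hypotheses of Proposition~\ref{Prop4.3}. At some time with $S/2\le s-s(t_1)\le S$, we have $\delta=o(1)$ as $\beta\to0$, uniformly over all such solutions.
\end{proposition}

\begin{proof}
Take $s(t_1)=0$, and write $\avg$ for the mean over $s\in[0,S]$. Fix $\kappa_0<\kappa_1<\kappa_2<\sqrt\theta$, and put $R_\beta=\log^2\beta$. By \eqref{eq4.7} and \eqref{eq4.9}, we may assume that $q$ is as close to one as needed.

\emph{The tail.} Integrate \eqref{eq3.8} and use $|\Gcal|\le C\beta^2$. This gives
\[
\avg\Ecal\le C+C\beta e^{2\Theta}S^{-1}\le C/\beta .
\]
Hence
\[
\avg\int_{|y|\ge R_\beta}e^{2\varphi(r/q)}\bigl(|\nabla v|^2+\langle\beta y\rangle^{-2}|v|^2\bigr)\le C\beta^{-2}.
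\]
For small $\beta$ we have $\varphi(r/q)\ge\kappa_2r$ on $[R_\beta,2R_\beta]$, and $\varphi$ is nondecreasing. Since $e^{-cR_\beta}$ is smaller than any power of $\beta$, and $Q_b$ decays faster than $e^{-\kappa_2r}$, we get
\begin{equation}\label{eq4.10}
\avg\mathcal T+\avg\int_{|y|\ge R_\beta}\bigl(|\nabla\eps|^2+\langle\beta y\rangle^{-2}|\eps|^2\bigr)\le C\beta^4,
\end{equation}
where $\mathcal T=\int_{R_\beta\le|y|\le2R_\beta}e^{2\kappa_1r}(|\nabla\eps|^2+|\eps|^2)$.

\emph{The interior.} Choose a smooth $A_1$ with $A_1'>0$, such that $A_1=r$ near zero and $A_1=r^{-2}e^{2\kappa_1r}$ for large $r$. Choose a smooth $k$ that vanishes near zero and equals $\kappa_1-1/r$ for large $r$. Apply Lemma~\ref{Lem3.1} to \eqref{eq4.3}, with $A=\chi_0(r/R_\beta)A_1$, where $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$. Now $Z$ is the reduced form of $\eps$, and
\[
U_r=\frac3{2r^3}+\partial_rV_v,\qquad |\partial_rV_v|\le C\min\{r^{-1},r^{-3}\}.
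\]
Near zero, $\Wcal\ge3/(2r^2)-C$. For large $r\le R_\beta$, \eqref{eq3.2} gives $\Wcal=A_1(2\kappa_1r^{-2}+O(r^{-3}))$. The first integral in \eqref{eq3.1} is therefore at least $c\,\mathcal P-C\|\eps\|_*^2-C\mathcal T$, where
\[
\mathcal P=\int_0^{R_\beta}A_1'\bigl(|Z_r+kZ|^2+r^{-2}|Z|^2\bigr)\dd r\ge c\,\Ncal,\qquad
\Ncal=\int_{|y|\le R_\beta}e^{2\kappa_0r}\bigl(|\nabla\eps|^2+|\eps|^2\bigr).
\]
The term $i(\lambda_s/\lambda)\Lambda\eps$ contributes
\[
\frac{\lambda_s}\lambda\int(A-rA')\Ima\bigl(\bar Z(Z_r+kZ)\bigr)\dd r,
\]
which is bounded by $C\beta R_\beta^2\,\mathcal P+C\mathcal T$. The source $N$ contributes at most $C\|e^{\kappa_1r}N\|_2(\mathcal P+\mathcal T)^{1/2}$. With \eqref{eq4.4}, we obtain
\[
\frac{\mathrm d}{\mathrm ds}\int Aj\ge c\,\Ncal-C\bigl(\|\eps\|_*^2+\beta^4+\mathcal T\bigr).
\]
We have $|\int Aj|\le Ce^{4R_\beta}\le C\beta^4S$. Averaging and using \eqref{eq4.10} gives
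\begin{equation}\label{eq4.11}
\avg\bigl(\Ncal+\|\eps\|_\beta^2\bigr)\le C\avg\|\eps\|_*^2+C\beta^4\le C\beta^2 .
\end{equation}

\emph{Compactness.} We claim that $\avg\|\eps\|_*^2=o(\beta^2)$. Otherwise there are $c_2>0$ and a sequence of solutions with $\beta_n\to0$ and $\avg\|\eps_n\|_*^2\ge2c_2\beta_n^2$. Since $\|\eps_n\|_*\le C\beta_n$, the inequality $\|\eps_n\|_*^2\ge c_2\beta_n^2$ holds on a subset of $[0,S_n]$ of measure at least $c_3S_n$. By \eqref{eq4.11} and the Hardy--Littlewood maximal inequality, the maximal function of $\Ncal_n\mathbf 1_{[0,S_n]}$ exceeds $C'\beta_n^2$ only on a set of measure at most $c_3S_n/4$, if $C'$ is large. We can therefore choose $s_n$, at distance at least $c_3S_n/4$ from both endpoints, such that
\[
\|\eps_n(s_n)\|_*^2\ge c_2\beta_n^2,\qquad
\frac1{2L}\int_{s_n-L}^{s_n+L}\Ncal_n\dd s\le C'\beta_n^2\quad(0<L\le c_3S_n/4).
\]

The functions $\zeta_n(s)=\eps_n(s_n+s)/\beta_n$ satisfy $\|\zeta_n(s)\|_{\beta_n}\le C$. By \eqref{eq4.5}, their time derivatives are bounded in $H^{-1}_{\rm loc}$. A subsequence converges in $C_{\rm loc}(\R;L^2_{\rm loc})$, and weakly in $\dot H^1$ at each time, to some $\zeta\in L^\infty(\R;H^1)$. The limit satisfies \eqref{eq2.7} and $\|\zeta(0)\|_*^2\ge c_2$. By \eqref{eq4.2} and \eqref{eq4.4}, $\zeta(s)\in\Xcal$. Passing to the limit in \eqref{eq4.5} gives
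\[
i\zeta_s-\Lcal\zeta=ip_1\Lambda Q+p_2Q+p_3|y|^2Q
\]
with bounded real functions $p_j(s)$. Pairing with $i|y|^2Q$, $\Lambda Q$ and $Q$ shows that $p_1=p_3=0$ and $p_2=-\ip\zeta{L_+Q}/m$. Thus $\zeta$ solves \eqref{eq2.6}, and Proposition~\ref{Prop2.2} gives $\zeta=0$. This contradiction proves the claim.

By \eqref{eq4.11}, there is now a time $s\in[S/2,S]$ at which $\|\eps\|_\beta=o(\beta)$. At that time $\lambda\le\lambda(t_1)e^{-\beta S/4}$, so also $\lambda|E|^{1/2}=o(\beta)$.
\end{proof}

It remains to show that $b$ actually decreases. For this we take $\beta$ smaller than $b$. The weight then grows faster than the core decays, and the core itself produces dissipation.

\begin{proposition}\label{Prop4.5}
For each $\nu\in(0,1/4]$ there are $\eta_\nu,\beta_\nu'>0$ with the following property. Suppose that $\beta\le\beta_\nu'$, that $b(t_1)=(1+2\nu)\beta$, and that
\[
(1+\nu)\beta\le b\le(1+3\nu)\beta,\qquad \delta\le\eta_\nu\qquad\text{on }[t_1,t_2].
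\]
Then $b(t_2)<(1+3\nu)\beta$ and $s(t_2)-s(t_1)\le e^{\pi/\beta}$.
\end{proposition}

\begin{proof}
Choose $\theta$ with $(1+\nu/2)^{-1}<\theta<1$. If $\eta_\nu$ and $\beta'_\nu$ are small, the interval is controlled, and \eqref{eq4.6}--\eqref{eq4.7} give $1/3\le q^2\le(1+\nu/2)^{-1}$. Fix $R'>R$. On $R\le r\le R'$, as $\beta\to0$, the function $\varphi$ tends to $\sqrt\theta(r-1-\log r)$, and $|w|-q^2Q(q\,\cdot)$ tends to zero in $L^2$. Hence
\[
\Ecal\ge c\int_R^{R'}r^{-4}e^{2(\sqrt\theta-q)r}\dd r-o(1).
\]
The exponent is positive, uniformly in $q$. Choosing $R'$ large and then $\beta$ small, we deduce from \eqref{eq3.8} and \eqref{eq3.6} that
\[
\frac{\mathrm d\Gcal}{\mathrm d\tau}\le-\beta e^{-2\Theta}\le-\beta e^{-\pi/\beta}.
\]
Since $\dd\tau\ge\dd s$, Lemma~\ref{Lem4.2} yields
\[
\frac\sigma8\bigl(b(t_2)-\beta\bigr)^2+\beta e^{-\pi/\beta}\bigl(s(t_2)-s(t_1)\bigr)
\le\Bigl(\frac\sigma8\,4\nu^2+C\eta_\nu^2+C\beta\Bigr)\beta^2 .
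\]
Both assertions follow when $\eta_\nu$ and $\beta'_\nu$ are small.
\end{proof}

\section{The log-log law}\label{Sec5}

\begin{proof}[Proof of Theorem~\ref{Thm1.1}]
We use the decomposition \eqref{eq4.1}--\eqref{eq4.2}, with $s(0)=0$.

\emph{Control for all $s$.} Fix $\theta_0\in(\kappa_0^2,1)$, and let $K$ be the corresponding constant in \eqref{eq4.9}. Choose $\bar\delta\le\delta_{\theta_0}$ with $2K\bar\delta\le\eta_{1/4}$. Then choose $\bar b\le\min\{\beta_{\theta_0},\beta'_{1/4},\bar\delta^2\}$ so small that, for $\beta\le\bar b$, we have $S\ge2$ and the quantity $o(1)$ in Proposition~\ref{Prop4.4} is at most $\bar\delta$. If $\delta_*$ and $b_*$ are small, then $\delta(0)\le\bar\delta$ and $b(0)\le\bar b/2$.

Suppose that $\delta(t_n)\le\bar\delta$ and $b(t_n)\le\bar b$. Propositions~\ref{Prop4.3} and \ref{Prop4.4} give a time $t_{n+1}$ such that $s(t_{n+1})\ge s(t_n)+1$ and $\delta(t_{n+1})\le\bar\delta$, with $b>0$ and $\delta\le\eta_{1/4}$ on $[t_n,t_{n+1}]$. As long as $\delta\le\eta_{1/4}$, Proposition~\ref{Prop4.5} with $\nu=1/4$ prevents $b$ from passing from $b(0)$ to $\frac76b(0)$. Thus $b(t_{n+1})\le\bar b$. Starting from $t=0$, the induction defines the decomposition for all $s\ge0$.

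By Proposition~\ref{Prop4.5} again, from any value the function $b$ reaches $5/6$ of that value in finite $s$-time, without first exceeding $7/6$ of it. Hence $b\to0$. Proposition~\ref{Prop4.4} now gives $\delta(t_n)\to0$, and \eqref{eq4.9} gives
\begin{equation}\label{eq5.1}
b(s)\to0,\qquad \delta(s)\to0\qquad(s\to\infty).
\end{equation}

\emph{The law for $b$.} Fix $\nu\in(0,1/4]$ and put $\mu=(1+\nu)/(1+2\nu)$. By \eqref{eq5.1}, Proposition~\ref{Prop4.5} applies at all large times. It gives increasing times $s_n\to\infty$ such that
\[
b(s_{n+1})=\mu b(s_n),\qquad s_{n+1}-s_n\le e^{\pi(1+2\nu)/b(s_n)},\qquad b\le(1+\nu)b(s_n)\ \text{ on }[s_n,s_{n+1}].
\]
Therefore $s_{n+1}\le s_1+ne^{\pi(1+2\nu)/b(s_n)}$, and
\[
\limsup_{s\to\infty}b(s)\log s\le\pi(1+\nu)(1+2\nu).
\]
For the reverse bound, fix $\theta\in(0,1)$. Given a large $s$, let $s'<s$ be the last time at which $b$ equals $\beta:=(1+\nu)b(s)$. Then $s'\to\infty$ as $s\to\infty$. By \eqref{eq4.9} and \eqref{eq5.1}, $b=(1+o(1))\beta$ on $[s',s'+S]$. Hence $s\ge S\ge\beta^2e^{\pi\theta/\beta}$, and $\liminf b(s)\log s\ge\pi\theta/(1+\nu)$. Letting $\nu\to0$ and $\theta\to1$, we obtain
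\[
b(s)\sim\frac\pi{\log s}.
\]

By \eqref{eq4.6}, $\log(1/\lambda)\sim\pi s/\log s$. So $T=\int_0^\infty\lambda^2\dd s$ is finite, and
\begin{equation}\label{eq5.2}
-\frac{\mathrm d}{\mathrm dt}\lambda^2\sim2b\sim\frac{2\pi}{\log|\log\lambda|}.
\end{equation}
Integrating up to $T$ gives $2\pi(T-t)\sim\lambda^2\log|\log\lambda|$, which is \eqref{eq1.3}. Since $\|\nabla h\|_2\le Cb\to0$, the first limit in \eqref{eq1.4} holds. In particular, $\|\nabla u(t)\|_2\to\infty$, and $T$ is the maximal existence time.

\emph{The limit in $L^2$.} By \eqref{eq5.2},
\begin{equation}\label{eq5.3}
\int_t^T\|\nabla u(t')\|_2\dd t'\le C\int_0^{\lambda(t)}\log|\log l|\dd l\le C\frac{\lambda(t)}{b(t)} .
\end{equation}
Let $0\le\chi\le1$ be smooth, equal to one for $|x|\le1$ and zero for $|x|\ge2$, and put $\chi_\varrho=\chi(\cdot/\varrho)$. By \eqref{eq2.2} and \eqref{eq5.3}, $(1-\chi_\varrho)u$ solves the linear Schr\"odinger equation with a source in $L^1((0,T);L^2)$. It therefore converges in $L^2$ as $t\uparrow T$. Thus there is $u^*\in L^2$ such that $u(t)\to u^*$ in $L^2(|x|>\varrho)$ for every $\varrho>0$.

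Fix $L>1$ and take $\varrho=L\lambda(t)/b(t)$, which tends to zero. The continuity equation and \eqref{eq5.3} give
\[
\Bigl|\int(1-\chi_\varrho)\bigl(|u^*|^2-|u(t)|^2\bigr)\Bigr|\le\frac CL .
\]
Also $\int\chi_\varrho|u(t)|^2\to m$, because $\int_{|y|\le2L/b}|\eps|^2\le CL^2\|\eps\|_b^2\to0$. Letting $t\uparrow T$ and then $L\to\infty$ shows that $M(u^*)=M(u)-m$. The difference $u-\lambda^{-2}e^{i\gamma}Q(\cdot/\lambda)$ converges weakly to $u^*$. Its squared norm is $M(u)-m-2\ip hQ$, which tends to $M(u^*)$. So the convergence is strong.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.2}]
For (i), take $M_*=m+1$ and put $\mu=M(u_0)-m$. Condition \eqref{eq1.5} gives $\|u_0-Q\|_\Sigma\le(\delta_1\mu)^{1/2}$, and hence $0<\mu\le C\delta_1$. Since $Q$ is a critical point of $E+M/2$,
\[
E(u_0)=-\frac\mu2\bigl(1+O(\delta_1)\bigr).
\]
Moreover, $J:=\Ima\int\bar u_0\,x\cdot\nabla u_0$ and $\|xu_0\|_2^2-\sigma$ are both $O((\delta_1\mu)^{1/2})$. Thus the polynomial
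\[
E\bigl(e^{-ib|x|^2/4}u_0\bigr)=E(u_0)-\frac b2J+\frac{b^2}8\|xu_0\|_2^2
\]
has a root $b_0=2(\mu/\sigma)^{1/2}(1+O(\delta_1^{1/2}))$. The datum $\tilde u_0=e^{-ib_0|x|^2/4}u_0$ has zero energy, and $\|\tilde u_0-Q_{b_0}\|_{H^1}\le C\delta_1^{1/2}b_0$. For small $\delta_1$, Theorem~\ref{Thm1.1} applies to the corresponding solution $\tilde u$. Its variance is
\[
\|x\tilde u(t)\|_2^2=\|xu_0\|_2^2-\bigl(2b_0\|xu_0\|_2^2-4J\bigr)t ,
\]
so its blow-up time satisfies $\tilde T<1/b_0$. By pseudoconformal invariance, the solution with datum $u_0$ is
\[
u(t,x)=\frac1{(1+b_0t)^2}\exp\Bigl(\frac{ib_0|x|^2}{4(1+b_0t)}\Bigr)\,
\tilde u\Bigl(\frac t{1+b_0t},\frac x{1+b_0t}\Bigr),\qquad 0\le t<T=\frac{\tilde T}{1-b_0\tilde T}.
\]

Let $\tilde\lambda,b,\tilde\eps$ be the parameters and remainder of $\tilde u$ at time $t/(1+b_0t)$. Then $u(t)$ has the form in \eqref{eq1.2}, with scale $\lambda=(1+b_0t)\tilde\lambda$, the same $b$, and remainder
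\[
\eps=(e^{i\phi}-1)Q_b+e^{i\phi}\tilde\eps,\qquad \phi=\frac{b_0\lambda^2|y|^2}{4(1+b_0t)} .
\]
The bounded variance of $\tilde u$ gives $\|y\tilde\eps\|_2\le C/\lambda$, so $\|\eps\|_b\le\|\tilde\eps\|_b+C\lambda$. As $t\uparrow T$, we have $\|\tilde\eps\|_b=o(b)$ by \eqref{eq5.1} and $\lambda=o(b)$ by \eqref{eq5.2}. Hence $u(t)$ satisfies \eqref{eq1.2} for $t$ near $T$, and $u_0\in\mathcal O$.

For (ii), take $M_*=M+1$. For small $a>0$, define $b_0$ by $\sigma b_0^2=4m((1+a)^2-1)$. The function $u_1=(1+a)e^{-ib_0|x|^2/4}Q$ has zero energy and mass less than $M$. It satisfies \eqref{eq1.2} with $\|\eps_0\|_{b_0}=O(b_0^2)$. Fix a radial $g\in C_c^\infty$ with $M(g)=1$, and put $g_L=L^{-2}g(\cdot/L)$. Choose $c_L>0$ so that $u_0=u_1+c_Lg_L$ has mass $M$. As $L\to\infty$, the numbers $c_L$ stay bounded, $\|g_L\|_{b_0}\to0$ by Hardy's inequality, and $E(u_0)\to0$. Thus $u_0$ satisfies \eqref{eq1.2} for large $L$.
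\end{proof}

\end{document}
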